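\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\U{{\mathcal U}}
\def\Z{{\mathcal Z}}
\def\k{\kappa}
\def\eps{\varepsilon}
\def\1{{\mathbf 1}}
\def\<{\langle}
\def\>{\rangle}
\def\botimes{\mathbin{\bar{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Relative commutants of free product inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the free product $\N\subset\M$ of a family of inclusions $\N_\k\subset\M_\k$, with at least two nontrivial $\N_\k$, has trivial relative commutant. No conditional expectations are assumed. This happens if and only if $\N$ is a factor and
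$\delta=\sum_\k\big(1-\|\Delta_{\M_\k}^{1/4}\Delta_{\N_\k}^{-1/4}\|_2^{-2}\big)>1$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For $\delta\le1$ the inclusion is quasi-split, apart from one exceptional case in which $\N$ is generated by two projections.

Consequently, every free product of two or more nontrivial half-sided modular inclusions with ergodic canonical endomorphism has trivial relative commutant, and every free product of two or more nontrivial Borchers triples has trivial double cone algebras. This settles the cases left open by Longo, Tanimoto and Ueda. In a free product of local M\"obius covariant nets, an inclusion of interval algebras is split if the inner distance is at least half the Hagedorn inverse temperature, and irreducible otherwise.
\end{abstract}

\section{Introduction}\label{introduction}

Several constructions in algebraic quantum field theory start from the algebra of an unbounded region, a half-line or a wedge, and define the observables of bounded regions as relative commutants. The data are a half-sided modular inclusion (HSMI) in one dimension \cite{Wiesbrock93, AZ05} and a Borchers triple in two dimensions \cite{Borchers92}. Whether they describe any local observable at all is then a question about an inclusion of von Neumann algebras. Such an inclusion has no vacuum-preserving conditional expectation, so few tools are available to answer it.

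Longo, Tanimoto and Ueda \cite{LTU19} studied this question for the free product $\N\subset\M$ of a family $(\N_\k\subset\M_\k,\Omega_\k)_{\k\in K}$. They proved that $\N'\cap\M=\CC\1$ when the family consists of infinitely many copies of one inclusion, and so obtained the first HSMIs with trivial relative commutant. They also found split free product inclusions, by arranging that the operators $T_\k=\Delta_{\M_\k}^{1/4}\Delta_{\N_\k}^{-1/4}$ of \cite{BDL07} have small trace norm on $\Omega_\k^\perp$. Finite or non-identical families of HSMIs and of Borchers triples were left undecided. In particular, it remained possible that the free product of two massive free fields has observables in large double cones.

Further HSMIs with trivial relative commutant have since been constructed by Lechner and Scotford \cite{LS22} through a deformation, and by Correa da Silva and Lechner \cite{CL23} from twisted Araki--Woods algebras. For zero twist the latter examples include some finite free products, namely of free Araki--Woods inclusions. Sufficient conditions of nuclearity type for the (quasi-)split property on various Fock spaces are given in \cite{DLR01, BM20, CL23, LR26}. For general free products the closest result is due to Garcia Guinto, Giritlioglu, Kumar R., Lee and Nelson \cite[Theorem A]{GGKLN26}. Assuming that each $\N_\k$, $\k=1,2$, is the range of a state-preserving conditional expectation, they show that the diffuse summand of $\N$ is irreducible in the corresponding corner of the ultrapower of $\M$ if and only if $\dim\N_1+\dim\N_2\ge5$.

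Here we solve the problem for arbitrary families in which at least two $\N_\k$ are nontrivial. The answer is governed by the number
\[
 \delta=\sum_{\k\in K}\Big(1-\frac1{\Tr T_\k^*T_\k}\Big)\in(0,\infty].
\]
We prove that the diffuse summand of $\N$ is irreducible in the corresponding corner of $\M$, or of its ultrapower, if and only if $\delta>1$. Hence \emph{$\N'\cap\M=\CC\1$ if and only if $\N$ is a factor and $\delta>1$}; factoriality of $\N$ is decided by Ueda's theorem \cite{Ueda11}. If $\delta\le1$, the critical value included, then $\N\subset\M$ is quasi-split, with one exception in which $\N$ is generated by two projections. Infinitely many identical inclusions give $\delta=\infty$. In the presence of state-preserving expectations one has $\Tr T_\k^*T_\k=\dim\N_\k$, and $\delta>1$ becomes the dimension condition of \cite{GGKLN26}.

For a proper HSMI or a wedge inclusion, $T_\k$ is not even compact. Thus two free components already destroy all local observables, whatever the size of the region. For a free product of local M\"obius covariant nets the criterion gives the exact splitting distance. It is half of the bound given by the trace class argument of \cite{LTU19}, and below it the relative commutant is trivial.

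For $\delta>1$ we construct a rank one operator in the $C^*$-algebra generated by $\N$ and $\M'$. The use of such operators to exclude central sequences goes back to Connes \cite{Connes76}, and the vacuum projection plays a similar role for HSMIs in \cite{LS22, CL23}. We sort words by their first and last letters, as is customary for free products (see e.g.\ \cite{Barnett95, Ueda11}). The usual arguments then average over unitaries in a centralizer. These are not available here, and we replace them by long words built from the $T_\k$ and localized in the modular spectrum. For $\delta\le1$ we write the vacuum state on $\N\odot\M'$ explicitly as a normal functional. The modular spectrum of a word defines a random walk, which we cut at its minimum as in the Wiener--Hopf factorization \cite[Chapter XII]{Feller71}.

Section \ref{preliminaries} fixes the notation and lists the results that we quote. The criterion is proved in Section \ref{inclusions} and stated in full as Theorem \ref{main}. Sections \ref{hsmi}, \ref{moebius} and \ref{borchers} apply it to HSMIs, M\"obius covariant nets and Borchers triples. Appendix \ref{walk} contains the random walk estimate needed when $\delta=1$.

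\section{Preliminaries}\label{preliminaries}

Inner products are linear in the second variable, $|\xi\>\<\eta|$ is the operator $\<\eta,\cdot\,\>\xi$, and $\odot$ is the algebraic tensor product. Subalgebras contain the unit. For a free ultrafilter $\U$ on $\mathbb N$, we write $\M^\U$ for the Ocneanu ultrapower.

\subsection{Algebraic QFT}\label{AQFT}

We follow the terminology of \cite[Section 2.1]{LTU19}, and call each of the following objects {\bf nontrivial} if its Hilbert space has dimension greater than one.

An inclusion $\N\subset\M$ with a common cyclic and separating unit vector $\Omega$ is a {\bf half-sided modular inclusion} if $\Ad\Delta_\M^{it}(\N)\subset\N$ for all $t\ge0$, or for all $t\le0$. By \cite{Wiesbrock93, AZ05} there is then a continuous unitary representation $U$ of $\RR$ fixing $\Omega$ such that $\N=\Ad U(1)(\M)$ and
\begin{equation}\label{eq:borchers}
 \Delta_\M^{it}U(a)\Delta_\M^{-it}=U(\Lambda_ta),
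\end{equation}
where $\Lambda_t$ is multiplication by $e^{2\pi t}$ or by $e^{-2\pi t}$. If the canonical endomorphism $\Ad J_\N J_\M$ is ergodic, the only $U$-invariant vectors are the multiples of $\Omega$ \cite[Section 2.1.1]{LTU19}.

A {\bf two-dimensional Borchers triple} $(\M,U,\Omega)$ consists of a von Neumann algebra with a cyclic and separating unit vector $\Omega$ and a positive energy representation $U$ of $\RR^2$. One requires that the $U$-invariant vectors are exactly the multiples of $\Omega$, and that $\Ad U(a)(\M)\subset\M$ for $a$ in the wedge $W_{\mathrm R}=\{a_1>|a_0|\}$. By Borchers' theorem \cite{Borchers92}, \eqref{eq:borchers} holds with the boosts $\Lambda_t$, which multiply the two lightray coordinates by $e^{\mp2\pi t}$. The double cone algebras are the translates of $\Ad U(a)(\M)'\cap\M$, $a\in W_{\mathrm R}$.

For a nontrivial {\bf local M\"obius covariant net} $\A$ on $S^1$ with unique vacuum, the algebras $\A(I)$ are type III factors. Let $L_0$ be the conformal Hamiltonian. If $\overline I\subset\tilde I$, let $\ell=\ell(\tilde I,I)$ be the inner distance; it is M\"obius invariant, and for concentric intervals of $\RR$ it is the logarithm of the ratio of their lengths. By \cite[Proposition 3.1]{BDL07}, $\Delta_{\A(\tilde I)}^{1/4}\Delta_{\A(I)}^{-1/4}$ equals $e^{-\ell L_0}$ up to unitary factors, so that
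\begin{equation}\label{eq:character}
 \big\|\Delta_{\A(\tilde I)}^{1/4}\Delta_{\A(I)}^{-1/4}\big\|_2^2=\Tr e^{-2\ell L_0}.
\end{equation}

\subsection{The split property and the $L^2$-embedding}\label{split}

Let $\Omega\in\H$ be a cyclic and separating unit vector for $\M$, let $\omega$ be its vector state, and let $\N\subset\M$. We do not assume that $\Omega$ is cyclic for $\N$; the operators $\Delta_\N$ and $J_\N$ act on $\K=\overline{\N\Omega}$. For $Z\in\N\odot\M'$ we use the notation
\[
 \pi(x\otimes y)=xy,\qquad \varphi(Z)=\<\Omega,\pi(Z)\Omega\>,\qquad \widehat Z=Z(\Omega\otimes\Omega)\in\K\otimes\H.
\]
The modular operator and conjugation of $(\N\botimes\M',\Omega\otimes\Omega)$ are $D=\Delta_\N\otimes\Delta_{\M'}$ and $\mathbf J=J_\N\otimes J_\M$, where $\Delta_{\M'}=\Delta_\M^{-1}$. Thus $\widehat{Z^*}=\mathbf JD^{1/2}\widehat Z$.

The inclusion is {\bf split} if there is an intermediate type I factor. We call it {\bf quasi-split} if $\pi$ extends to a normal representation of $\N\botimes\M'$ (cf.\ \cite{Fidaleo97}). Since $\pi$ is the GNS representation of $\varphi$, it is equivalent that $\varphi$ extends to a normal functional; such an extension is positive by Kaplansky's density theorem. If $\N$ and $\M$ are type III factors, quasi-split implies split. Indeed, $\pi$ and the representation on $\K\otimes\H$ are then normal representations of a type III factor with $\sigma$-finite commutants, hence unitarily equivalent. The image of $\B(\K)\otimes\1$ is an intermediate type I factor, and $\N'\cap\M\cong\N^{\mathrm{op}}\botimes\M$.

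The {\bf $L^2$-embedding} $T:\K\to\H$ of \cite{BDL07} is defined by
\[
 T\Delta_\N^{1/4}x\Omega=\Delta_\M^{1/4}x\Omega,\qquad x\in\N.
\]
It is a contraction, because
$\|\Delta_\M^{1/4}x\Omega\|^2=\frac1\pi\int_0^\infty\inf_{y\in\M}\big(\|y^*\Omega\|^2+s\|(x-y)\Omega\|^2\big)s^{-3/2}ds$
and the same formula holds for $\N$. From the definition, $T\Omega=T^*\Omega=\Omega$ and $TJ_\N=J_\M T$. A superscript $\circ$ denotes the orthogonal complement of $\Omega$ in a Hilbert space, the component of a vector in that complement, or the kernel of $\omega$ in an algebra. The number
\[
 t=\|T|_{\K^\circ}\|_2^2=\Tr T^*T-1\in[0,\infty]
\]
satisfies $t\le\dim\N-1$, and $t>0$ unless $\N=\CC\1$.

Define $\beta(\xi\otimes\eta)=\<J_\M\eta,T\xi\>$ on $\K^\circ\odot\H^\circ$. Then $\sum_{i,j}|\beta(\xi_i\otimes\eta_j)|^2=t$ for any orthonormal bases. For $a\in\N^\circ$ and $b\in(\M')^\circ$ we have $\<b^*\Omega,a\Omega\>=\<J_\M\Delta_{\M'}^{1/4}b\Omega,\Delta_\M^{1/4}a\Omega\>$, that is,
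\begin{equation}\label{eq:beta}
 \varphi(z)=\beta(D^{1/4}\widehat z\,),\qquad z\in\N^\circ\odot(\M')^\circ.
\end{equation}
Moreover, $|\varphi(a\otimes b)|$ is bounded by both $\|a\Omega\|\|b^*\Omega\|$ and $\|a^*\Omega\|\|b\Omega\|$. As $\N^\circ\Omega$ and $(\M')^\circ\Omega$ are cores for $\Delta_\N^{1/2}$ on $\K^\circ$ and $\Delta_{\M'}^{1/2}$ on $\H^\circ$, we get
\begin{equation}\label{eq:betabound}
 |\beta(\xi\otimes\eta)|\le\|\Delta_\N^{\pm1/4}\xi\|\,\|\Delta_{\M'}^{\mp1/4}\eta\|
\end{equation}
whenever $\xi$ and $\eta$ have bounded spectral support for $\log\Delta_\N$ and $\log\Delta_{\M'}$, respectively.

If $t<\infty$, then $\beta=\<\Theta,\cdot\,\>$ with $\Theta=\sum_i\xi_i\otimes J_\M T\xi_i\in\K^\circ\otimes\H^\circ$. This vector does not depend on the orthonormal basis $(\xi_i)$ of $\K^\circ$, and
\begin{equation}\label{eq:theta}
 \|\Theta\|^2=t,\qquad \mathbf J\Theta=\Theta.
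\end{equation}

\subsection{Free products of von Neumann algebras}\label{freeproduct}

Let $\M_\k\subset\B(\H_\k)$, $\k\in K$, have cyclic and separating unit vectors $\Omega_\k$. A {\bf word} is a finite sequence $w=(\k_1,\dots,\k_n)$ in $K$ with $\k_j\ne\k_{j+1}$, and $|w|=n$ is its length. The free product Hilbert space is $\H=\bigoplus_w\H_w$, where $\H_w=\H_{\k_1}^\circ\otimes\cdots\otimes\H_{\k_n}^\circ$ and $\H_\emptyset=\CC\Omega$. We identify each $\Omega_\k$ with $\Omega$. Let $P_\Omega$ be the projection onto $\CC\Omega$, and let $F_\k$ and $E_\k$ be the projections onto the sum of those $\H_w$ for which $w$ begins, respectively ends, with $\k$.

There are left and right actions $\lambda_\k,\rho_\k$ of $\B(\H_\k)$ on $\H$ \cite{Voiculescu85}. If $\<\Omega,a\Omega\>=0$, $\eta\in(\1-F_\k)\H$ and $\xi\in\H_\k^\circ$, then
\begin{equation}\label{eq:action}
 \lambda_\k(a)\eta=a\Omega\otimes\eta,\qquad
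 \lambda_\k(a)(\xi\otimes\eta)=(a\xi)^\circ\otimes\eta+\<a^*\Omega,\xi\>\eta,
\end{equation}
where $\xi\otimes\Omega$ means $\xi$. The action $\rho_\k$ is the mirror image. In particular, $\lambda_\k(a)$ commutes with $E_\iota$ for $\iota\ne\k$ and with $E_\k+P_\Omega$, while $\rho_\k(b)$ commutes with $F_\iota$ for $\iota\neq\k$ and with $F_\k+P_\Omega$.

The free product is $\M=\bigvee_\k\lambda_\k(\M_\k)$. The vector $\Omega$ is cyclic and separating for it, and $\M'=\bigvee_\k\rho_\k(\M_\k')$. The modular group acts on each $\H_w$ as the tensor product of the $\Delta_{\M_{\k_j}}^{it}$, and $J_\M$ acts as the tensor product of the $J_{\M_{\k_j}}$ followed by reversal of the order; see \cite{Voiculescu85} and \cite[Section 2.3]{LTU19}. From now on we omit $\lambda_\k$ on elements of $\M_\k$ and $\rho_\k$ on elements of $\M_\k'$.

We shall use the following structure theorem. It is stated for two components in the references, and the general case follows by grouping all components but one.

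\begin{theorem}[{\cite[Theorem 4.1]{Ueda11}, \cite[Theorem 1.1]{Dykema93}}]\label{ueda}
Let $\N$ be a free product, with respect to faithful normal states, of von Neumann algebras of which at least two are different from $\CC\1$. Let $e$ be the unit of its diffuse summand. Then $e\ne0$ and $\N(\1-e)$ is finite dimensional. The algebra $\N e$ fails to be a factor precisely when there are only two nontrivial components and both are two-dimensional.
\end{theorem}

If one component is diffuse, it has no nonzero finite dimensional normal representation. In that case $e=\1$ and $\N$ is a factor.

\section{Free products of inclusions}\label{inclusions}

Let $(\M_\k,\Omega_\k)_{\k\in K}$ and $\M$ be as in Section \ref{freeproduct}, with $K$ of any cardinality. Let $\N_\k\subset\M_\k$ be von Neumann subalgebras, \emph{at least two of which are different from $\CC\1$}. The algebra $\N=\bigvee_\k\N_\k\subset\M$ is the free product of the $\N_\k$, and $\K=\overline{\N\Omega}$ is the free product of the spaces $\K_\k=\overline{\N_\k\Omega}$. We denote by $e$ the unit of the diffuse summand of $\N$. The objects of Section \ref{split} carry the index $\k$ when they refer to $\N_\k\subset\M_\k$, and no index when they refer to $\N\subset\M$. Put
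\[
 p_\k=1-\frac1{\Tr T_\k^*T_\k}=\frac{t_\k}{1+t_\k}\in[0,1],\qquad \delta=\sum_{\k\in K}p_\k ,
\]
where $p_\k=1$ if $t_\k=\infty$.

Let $V_\k=\N_\k^\circ\odot(\M_\k')^\circ\subset\N\odot\M'$. Since $\pi(a\otimes b)=ab=ba$, it follows from \eqref{eq:action} that for $z\in V_\k$ and $\iota\ne\k$
\begin{equation}\label{eq:letter}
 \pi(z)F_\iota\H\subset F_\k\H,\qquad \pi(z)E_\iota\H\subset E_\k\H,\qquad \pi(z)\Omega\in\varphi(z)\Omega+\H_\k^\circ.
\end{equation}
For a word $w=(\k_1,\dots,\k_n)$ we identify $\L_w=\bigotimes_{j=1}^n(\K_{\k_j}^\circ\otimes\H_{\k_j}^\circ)$ with the subspace
\[
 (\K_{\k_1}^\circ\otimes\cdots\otimes\K_{\k_n}^\circ)\otimes(\H_{\k_n}^\circ\otimes\cdots\otimes\H_{\k_1}^\circ)\subset\K\otimes\H,
\]
and we put $\L_\emptyset=\CC(\Omega\otimes\Omega)$ and $\L=\bigoplus_w\L_w$. Then $\mathbf J\L=\L$, and $D$ acts on $\L_w$ as $\bigotimes_jD_{\k_j}$. For $z_j\in V_{\k_j}$ and $Z=z_1\cdots z_n$ we have
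\begin{equation}\label{eq:product}
 \widehat Z=\widehat z_1\otimes\cdots\otimes\widehat z_n\in\L_w,\qquad \varphi(Z)=\varphi(z_1)\cdots\varphi(z_n).
\end{equation}

\subsection{The case $\delta>1$}

Assume that $\delta>1$. Choose a finite set $K_0\subset K$ and numbers $0<r_\k<t_\k$, $\k\in K_0$, with $\sum_{\k\in K_0}r_\k/(1+r_\k)>1$. Fix an element of $K_0$ and call it $1$. Let $W_n$ be the set of words of length $n$ in $K_0$ which begin with $1$ and do not end with $1$. Let $\Z_n$ be the linear span of the products $z_1\cdots z_n$ with $z_j\in V_{\k_j}$ and $(\k_1,\dots,\k_n)\in W_n$. Note that $\Z_n\Z_m\subset\Z_{n+m}$. We decompose
\begin{equation}\label{eq:flag}
 \H=\H_{11}\oplus\H_{12}\oplus\H_{21}\oplus\CC\Omega\oplus\H_{22},
\end{equation}
where $\H_{11}=F_1E_1\H$, $\H_{12}=F_1(\1-E_1)\H$, $\H_{21}=(\1-F_1)E_1\H$, and $\H_{22}$ corresponds to the nonempty words that neither begin nor end with $1$. Let $\gamma_{ij}(Z)$ be the norm of the compression of $\pi(Z)$ to $\H_{ij}$. Finally, for $z=\sum_ia_i\otimes b_i\in V_\k$ put
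\[
 A(z)=\sum_i|a_i\Omega\>\<b_i^*\Omega|\in\B(\H_\k^\circ),\qquad \nu(z)=\max\{\|A(z)\|,\|A(z^*)\|\}.
\]

\begin{lemma}\label{triangular}
Let $Z\in\Z_n$.
\begin{enumerate}[{\rm(1)}]
\item $\pi(Z)$ is upper triangular with respect to \eqref{eq:flag}, and $\pi(Z)\Omega\in\varphi(Z)\Omega+\H_{11}$.
\item $\gamma_{11}(Z)=\|\widehat Z\|$ and $\gamma_{22}(Z)=\|D^{1/2}\widehat Z\|$. On $\H_{11}$, $\pi(Z)$ increases the length of words by exactly $2n$.
\item If $Z=\sum_{w\in W_n}z_{\k_1}\cdots z_{\k_n}$ for a family $z_\k\in V_\k$, $\k\in K_0$, with $\nu(z_\k)\le\nu_0$, then $\gamma_{12}(Z)\le\nu_0^n$ and $\gamma_{21}(Z)\le\nu_0^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:letter}, $\pi(Z)$ leaves $F_1\H=\H_{11}\oplus\H_{12}$ and $E_1\H=\H_{11}\oplus\H_{21}$ invariant, hence also their intersection and their sum. The assertion on $\pi(Z)\Omega$ also follows from \eqref{eq:letter}, as $\H_\k^\circ\subset F_\k E_\k\H$.

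(2) If $z_j=a_j\otimes b_j$ and $\eta\in\H_{11}$, then, since $\k_n\ne1$,
\[
 \pi(z_1\cdots z_n)\eta=a_1\Omega\otimes\cdots\otimes a_n\Omega\otimes\eta\otimes b_n\Omega\otimes\cdots\otimes b_1\Omega .
\]
As $n$ is fixed, this gives $\|\pi(Z)\eta\|=\|\widehat Z\|\|\eta\|$. In the same way, since $\k_1=1$, the adjoint $\pi(Z^*)$ maps $\H_{22}$ into itself and multiplies norms there by $\|\widehat{Z^*}\|=\|D^{1/2}\widehat Z\|$.

(3) Define an operator $R$ on $\H$ by
\[
 R(\eta_1\otimes\cdots\otimes\eta_m)=A(z_\k)\eta_m\otimes\eta_1\otimes\cdots\otimes\eta_{m-1}
\]
on those $\H_w$ for which $w$ ends with some $\k\in K_0$ and does not begin with $\k$, and by $R=0$ on all other $\H_w$. Distinct summands are mapped into distinct summands, so $\|R\|\le\nu_0$. Let $\k\in K_0$, $\iota\ne\k$ and $\eta\in F_\iota\H$. Then
\[
 \pi(z_\k)\eta-F_\k R\eta\in F_\k E_\k\H .
\]
Indeed, the left factor of $z_\k$ adds a letter $\k$ at the beginning. The right factor produces a word ending with $\k$, except for the term in which it removes a last letter $\k$, and that term is $F_\k R\eta$. By \eqref{eq:letter} and induction, for $\eta\in F_1\H$ and $w\in W_n$,
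\[
 \pi(z_{\k_1}\cdots z_{\k_n})\eta-F_{\k_1}RF_{\k_2}R\cdots F_{\k_n}R\eta\in\H_{11}.
\]
We sum over $w$. Since $R=\sum_{\k\in K_0}F_\k R$ and $F_\k RF_\k=0$, we obtain $\pi(Z)\eta-F_1R^n\eta\in\H_{11}$, whence $\gamma_{12}(Z)\le\nu_0^n$. The proof for $\gamma_{21}$ is the mirror image, with $\sum_i|b_i\Omega\>\<a_i^*\Omega|=A(z^*)^*$ in place of $A(z)$.
\end{proof}

The next lemma is where the value of $\delta$ enters.

\begin{lemma}\label{block}
For some $n$ there is $B\in\Z_{2n}$ such that $\varphi(B)=1$ and $\gamma_{ij}(B)<1$ for all $i,j\in\{1,2\}$.
\end{lemma}
\begin{proof}
\emph{Counting words.} Let $\varrho>1$ be the solution of $\sum_{\k\in K_0}r_\k/(\varrho+r_\k)=1$. Put $u_\k=1/(\varrho+r_\k)<1$ and $r_w=r_{\k_1}\cdots r_{\k_n}$. Then $\sum_{\k\ne\iota}r_\k u_\k=\varrho u_\iota$, so the sum of $r_wu_{\k_n}$ over the words of length $n$ in $K_0$ beginning with $1$ is $r_1u_1\varrho^{n-1}$. Each of these words lies in $W_n$, or lies in $W_{n+1}$ after a fixed letter different from $1$ is appended. Hence there is $c>0$ with
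\begin{equation}\label{eq:growth}
 \sum_{w\in W_n}r_w\ge c\varrho^n\quad\text{for infinitely many }n.
\end{equation}

\emph{Localization in the modular spectrum.} Fix $\eps>0$ with $e^{\eps/2}<\varrho$. For $\k\in K_0$ take orthonormal bases $(\xi_i)$ of $\K_\k^\circ$ and $(\eta_j)$ of $\H_\k^\circ$ such that $\xi_i$ has spectral support in $[m_i\eps,(m_i+1)\eps)$ for $\log\Delta_{\N_\k}$ and $\eta_j$ has spectral support in $[m'_j\eps,(m'_j+1)\eps)$ for $\log\Delta_{\M_\k'}$, where $m_i,m'_j\in\ZZ$. We keep only finitely many $i$ and finitely many $j$, enough to have $\sum_{i,j}|\beta_\k(\xi_i\otimes\eta_j)|^2\ge r_\k$. To a label $l=(\k,i,j)$ we attach
\[
 v_l=\xi_i\otimes\eta_j,\qquad c_l=\overline{\beta_\k(v_l)},\qquad d_l=m_i+m'_j .
\]
For a sequence of labels $L=(l_1,\dots,l_n)$ whose indices $\k$ form a word in $W_n$, let $v_L=v_{l_1}\otimes\cdots\otimes v_{l_n}\in\L$, $c_L=\prod_kc_{l_k}$ and $d_L=\sum_kd_{l_k}$. The $v_L$ are orthonormal, $\sum_L|c_L|^2\ge\sum_{W_n}r_w$, and $d_L$ takes $O(n)$ values. By \eqref{eq:growth} we can fix $n$ and $d\in\ZZ$ such that
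\[
 \sigma:=\sum_{d_L=d}|c_L|^2>e^{n\eps/2}.
\]
The vector $X=\sum_{d_L=d}c_Lv_L$ has $\|X\|^2=\sigma$, and its spectral support for $\log D$ lies in $[d\eps,(d+2n)\eps]$. Therefore
\begin{equation}\label{eq:X}
 \|D^{-1/4}X\|\,\|D^{1/4}X\|\le e^{n\eps/2}\sigma<\sigma^2 .
\end{equation}

\emph{Passing to the algebras.} Choose $a_i\in\N_\k^\circ$ and $b_j\in(\M_\k')^\circ$ such that $a_i\Omega$ approximates $\Delta_{\N_\k}^{-1/4}\xi_i$ and $b_j\Omega$ approximates $\Delta_{\M_\k'}^{-1/4}\eta_j$, in the graph norms of $\Delta_{\N_\k}^{1/2}$ and $\Delta_{\M_\k'}^{1/2}$. Limits in the rest of the proof refer to these finitely many approximations. Put $z_l=a_i\otimes b_j$ and $z_\k(\theta)=\sum_{l=(\k,i,j)}e^{\mathrm{i}d_l\theta}c_lz_l$, and define $Z,Z^\natural\in\Z_n$ by
\begin{align*}
 Z&=\sum_{d_L=d}c_Lz_{l_1}\cdots z_{l_n}
 =\int_0^{2\pi}e^{-\mathrm{i}d\theta}\sum_{w\in W_n}z_{\k_1}(\theta)\cdots z_{\k_n}(\theta)\,\frac{d\theta}{2\pi},\\
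 Z^\natural&=\sum_{d_L=d}\overline{c_L}z_{l_1}^*\cdots z_{l_n}^*
 =\int_0^{2\pi}e^{\mathrm{i}d\theta}\sum_{w\in W_n}z_{\k_1}(\theta)^*\cdots z_{\k_n}(\theta)^*\,\frac{d\theta}{2\pi}.
\end{align*}
By \eqref{eq:beta} and \eqref{eq:product}, $\varphi(Z)=\overline{\varphi(Z^\natural)}\to\sigma$. The vectors $\widehat{Z^\natural}$ and $\widehat{Z^*}$ differ only by reversal of the order of the tensor factors, and so do $\widehat{(Z^\natural)^*}$ and $\widehat Z$. Hence Lemma \ref{triangular}(2) gives
\begin{equation}\label{eq:limits}
 \gamma_{11}(Z)=\gamma_{22}(Z^\natural)\to\|D^{-1/4}X\|,\qquad
 \gamma_{22}(Z)=\gamma_{11}(Z^\natural)\to\|D^{1/4}X\|.
\end{equation}

Next, $A(z_\k(\theta))$ converges in norm, uniformly in $\theta$, to
\[
 A_\theta=\sum_{i,j}e^{\mathrm{i}(m_i+m_j')\theta}\,\overline{\beta_\k(\xi_i\otimes\eta_j)}\,
 \big|\Delta_{\N_\k}^{-1/4}\xi_i\big\>\big\<J_{\M_\k}\Delta_{\M_\k'}^{1/4}\eta_j\big| .
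\]
For unit vectors $\xi\in\K_\k^\circ$ and $\eta\in\H_\k^\circ$ we have $\overline{\<\xi,A_\theta J_{\M_\k}\eta\>}=\beta_\k(\xi'\otimes\eta')$, where
\[
 \xi'=\sum_ie^{-\mathrm{i}m_i\theta}\<\Delta_{\N_\k}^{-1/4}\xi_i,\xi\>\xi_i,\qquad
 \eta'=\sum_je^{-\mathrm{i}m'_j\theta}\<\Delta_{\M_\k'}^{1/4}\eta_j,\eta\>\eta_j .
\]
Bessel's inequality in each of the spectral subspaces of width $\eps$ shows that $\|\Delta_{\N_\k}^{1/4}\xi'\|\le e^{\eps/4}$ and $\|\Delta_{\M_\k'}^{-1/4}\eta'\|\le e^{\eps/4}$. Thus $\|A_\theta\|\le e^{\eps/2}$ by \eqref{eq:betabound}. The limit of $A(z_\k(\theta)^*)$ is estimated in the same way, using the other choice of signs in \eqref{eq:betabound}. By Lemma \ref{triangular}(3) and the two integral formulas, the upper limits of $\gamma_{12}$ and $\gamma_{21}$ on $Z$ and on $Z^\natural$ are at most $e^{n\eps/2}<\sigma$.

Put $B=ZZ^\natural/|\varphi(Z)|^2$. Diagonal entries of triangular matrices multiply, so $\varphi(B)=1$ and $\gamma_{ij}(B)\le\gamma_{ij}(Z)\gamma_{ij}(Z^\natural)/|\varphi(Z)|^2$. By \eqref{eq:X}, \eqref{eq:limits} and the last paragraph, all four numbers are less than $1$ once the approximations are close enough.
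\end{proof}

\begin{lemma}\label{rankone}
The powers $\pi(B)^m$ converge in norm to an operator $G$ of rank one. Its range is spanned by $\zeta=G\Omega=\Omega+\zeta'$, where $\zeta'$ is an absolutely convergent sum of vectors in $\H_{11}$, each supported on words of a single length.
\end{lemma}
\begin{proof}
The operator $\pi(B)$ is triangular. Its diagonal entries have norm less than $1$, except for the entry $1$ on $\CC\Omega$. So its spectrum lies in the union of $\{1\}$ and a disc about $0$ of radius less than $1$. The entries of the resolvent are finite sums of products in which each diagonal resolvent occurs at most once. Collecting the terms that pass through $\CC\Omega$, we find near $s=1$
\[
 (s-\pi(B))^{-1}=(s-1)^{-1}Q_1(s)P_\Omega Q_2(s)+Q_3(s)
\]
with holomorphic $Q_1,Q_2,Q_3$. The pole is thus simple, its residue $G$ has rank at most one, and $\pi(B)^m\to G$ in norm.

The vector $v_0=\pi(B)\Omega-\Omega$ lies in $\H_{11}$ and involves finitely many lengths, and $G\Omega=\Omega+\sum_{m\ge0}\pi(B)^mv_0\ne0$. The assertion on $\zeta'$ follows from Lemma \ref{triangular}(2) and $\gamma_{11}(B)<1$.
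\end{proof}

Let $q$ be the projection onto the closure of $\pi(\N\odot\M')\zeta$. It belongs to $\N'\cap\M$. We have to show that it is large.

\begin{lemma}\label{support}
$e\le q$.
\end{lemma}
\begin{proof}
Fix $\k\in K_0\setminus\{1\}$. By Lemma \ref{rankone}, the map $\eta\mapsto\zeta'\otimes\eta$ from $F_\k\H$ to $F_1\H$ is bounded, say by $C$. Let $y=b_m\cdots b_1$ with $b_j\in(\M_{\k_j}')^\circ$, where $(\k_1,\dots,\k_m)$ is a word beginning with $\k$. Then $y\zeta=y\Omega+\zeta'\otimes y\Omega$, and the vectors $y\Omega$ are total in $F_\k\H$. Hence $\eta+\zeta'\otimes\eta\in q\H$ for all $\eta\in F_\k\H$. For $\xi\in(\1-q)\H$ we deduce $\|F_\k\xi\|\le C\|F_1\xi\|$, and so
\begin{equation}\label{eq:tail}
 \|\xi\|\le(1+C)\|(\1-F_\k)\xi\|.
\end{equation}

By centering and normalizing a nontrivial projection in each of $\N_\k$ and $\N_1$, we obtain self-adjoint $a_1\in\N_\k^\circ$ and $a_2\in\N_1^\circ$ with $a_j^2=\1+\alpha_ja_j$, $\alpha_j\in\RR$. Then $a_j^{-1}=a_j-\alpha_j$, so $g=a_1a_2$ is invertible and
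\[
 h=g+g^{-1}=a_1a_2+a_2a_1-\alpha_1a_2-\alpha_2a_1+\alpha_1\alpha_2
\]
is self-adjoint. By \eqref{eq:action}, $(g^m)^*=(a_2a_1)^m$ maps $(\1-F_\k)\H$ isometrically into $\bigoplus_{|w|\ge2m}\H_w$. Hence $(\1-F_\k)g^m\to0$ strongly. Since $g$ commutes with $q$, \eqref{eq:tail} shows that $g^m(\1-q)\to0$ strongly.

We have $g^{-m}=\mathsf U_m(h/2)-\mathsf U_{m-1}(h/2)g$ for the Chebyshev polynomials $\mathsf U_m(\cos\theta)=\sin((m+1)\theta)/\sin\theta$. Therefore $\sup_m\|f(h)g^{-m}\|<\infty$ for every continuous $f$ with compact support in $(-2,2)$. Letting $m\to\infty$ in $f(h)(\1-q)=f(h)g^{-m}\,g^m(\1-q)$, we get $f(h)(\1-q)=0$.

The vectors $g^m\Omega$, $m\ge0$, are orthonormal, and $hg^m\Omega=g^{m+1}\Omega+g^{m-1}\Omega$. So the vectors $k^{-1/2}\sum_{m=1}^ke^{\mathrm{i}m\theta}g^m\Omega$ are approximate eigenvectors of $h$ for $2\cos\theta$, and the spectrum of $h$ contains $[-2,2]$. It follows that the $\sigma$-weakly closed two-sided ideal $\{x\in\N:x(\1-q)=0\}$ is infinite dimensional. Since $p_\iota\le1-1/\dim\N_\iota$, the assumption $\delta>1$ rules out the case of two two-dimensional components. By Theorem \ref{ueda}, $\N e$ is a factor and $\N(\1-e)$ is finite dimensional. Hence the ideal contains $e$.
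\end{proof}

\begin{proposition}\label{irreducible}
If $\delta>1$, then $(\N e)'\cap(e\M e)^\U=\CC e$ for every free ultrafilter $\U$.
\end{proposition}
\begin{proof}
Let a bounded sequence $(y_n)$ in $e\M e$ represent an element $y$ of this algebra. All limits are taken along $\U$. We have $[y_n,x]=[y_n,xe]\to0$ strongly for $x\in\N$, and $y_n$ commutes with $\M'$. Thus $[y_n,X]\to0$ strongly for every $X$ in the norm closure of $\pi(\N\odot\M')$, and in particular for $X=G$. Write $Gy_n\Omega=\chi_n\zeta$ and $\chi=\lim\chi_n$. Then $(y_n-\chi)\zeta\to0$, hence $(y_n-\chi)X\zeta\to0$ for all such $X$, that is, $(y_n-\chi)q\to0$ strongly. By Lemma \ref{support}, $(y_n-\chi e)\Omega=(y_n-\chi)e\Omega\to0$. The ultrapower of $\omega$ is faithful, so $y=\chi e$.
\end{proof}

\subsection{The case $\delta\le1$}

We call the family {\bf exceptional} if exactly two of the $\N_\k$ are nontrivial, both are two-dimensional, and $\delta=1$. A product $a_1\cdots a_n$ with $a_j\in\N_{\k_j}^\circ$ is said to be {\bf reduced of type} $w$ if $w=(\k_1,\dots,\k_n)$ is a word, and likewise for products of elements of the $(\M_\k')^\circ$. The unit is reduced of type $\emptyset$. Consider the maps
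\[
 \Phi(x)=x-\sum_\k E_\k xE_\k,\qquad \Phi'(y)=y-\sum_\k F_\k yF_\k
\]
on $\B(\H)$. Each is a difference of two normal completely positive maps, so $\Phi\otimes\Phi'$ is a normal map on $\B(\H\otimes\H)$. The following identity is in the spirit of the computations for radial multipliers in \cite{HM12}.

\begin{lemma}\label{cut}
For reduced products $a_1\cdots a_n\in\N$ and $b_1\cdots b_n\in\M'$,
\[
 \Phi(a_1\cdots a_n)=\sum_{k=0}^na_1\cdots a_kP_\Omega a_{k+1}\cdots a_n,\qquad
 \Phi'(b_1\cdots b_n)=\sum_{k=0}^nb_1\cdots b_kP_\Omega b_{k+1}\cdots b_n .
\]
\end{lemma}
\begin{proof}
Let $x=a_1\cdots a_n$. We have $[a_k,E_\k]=0$ for $\k\ne\k_k$ and $[a_k,E_{\k_k}]=[P_\Omega,a_k]$. Hence
\[
 \Phi(x)=xP_\Omega+\sum_\k[x,E_\k]E_\k
 =xP_\Omega+\sum_{k=1}^na_1\cdots a_{k-1}[P_\Omega,a_k]a_{k+1}\cdots a_nE_{\k_k}.
\]
The vector $(a_k\cdots a_n)^*\Omega$ lies in $E_{\k_k}\H$, while $(a_{k+1}\cdots a_n)^*\Omega$ is orthogonal to this space. So the $k$-th term is $a_1\cdots a_{k-1}P_\Omega a_k\cdots a_n$. The second formula is the mirror image.
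\end{proof}

\begin{proposition}\label{quasisplit}
If $\delta\le1$ and the family is not exceptional, then $\N\subset\M$ is quasi-split.
\end{proposition}
\begin{proof}
At least two $p_\k$ are positive, so all $p_\k<1$, and the vectors $\Theta_\k$ exist. Let $\mu_\k$ be the spectral measure of $\frac12\log D_\k$ in the vector $\Theta_\k$. By \eqref{eq:theta} it is a symmetric measure on $\RR$ of mass $t_\k$.

We first check that, if $\delta=1$, then some $\mu_\k$ is not concentrated at $0$. Suppose that $\mu_\k$ is concentrated at $0$. Then $D_\k\Theta_\k=\Theta_\k$, and \eqref{eq:beta} gives
\[
 \<a^*\Omega,b\Omega\>=\<\Theta_\k,a\Omega\otimes b\Omega\>=\<J_{\M_\k}b\Omega,T_\k a\Omega\>,\qquad a\in\N_\k^\circ,\ b\in(\M_\k')^\circ .
\]
So $\|a^*\Omega\|=\|T_\k a\Omega\|\le\|a\Omega\|$. Exchanging $a$ and $a^*$ we get equality. Thus $T_\k$ is an isometry and $p_\k=1-1/\dim\N_\k$. If this holds for all $\k$ and $\delta=1$, the family is exceptional.

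For $s\in\RR^n$ put $S_k=s_1+\dots+s_k$ and $S_0=0$, and let
\[
 C_n^-=\{s:S_n<S_k\text{ for }0\le k<n\},\qquad C_n^+=\{s:S_k\ge0\text{ for }0\le k\le n\}.
\]
Sorting by the first time $k$ at which $(S_0,\dots,S_n)$ attains its minimum, we obtain a partition
\begin{equation}\label{eq:partition}
 \RR^n=\bigsqcup_{k=0}^nC_k^-\times C_{n-k}^+ .
\end{equation}
For $w=(\k_1,\dots,\k_n)$, let functions of $s$ act on $\L_w$ through the commuting operators $s_j=\frac12\log D_{\k_j}$. Then $D^{1/2}=e^{S_n}$ on $\L_w$, and the joint spectral measure in $\Theta_w=\bigotimes_j\Theta_{\k_j}$ is $\mu_w=\mu_{\k_1}\times\cdots\times\mu_{\k_n}$. Define
\[
 \xi_w^-=1_{C_n^-}\,e^{S_n/2}\,\Theta_w,\qquad \xi_w^+=1_{C_n^+}\,e^{-S_n/2}\,\Theta_w,\qquad \xi_\emptyset^\pm=\Omega\otimes\Omega .
\]
By Lemma \ref{green} in the appendix,
\[
 \sum_w\|\xi_w^+\|^2=1+\sum_{n\geq1}\sum_{|w|=n}\int_{C_n^+}e^{-S_n}\,d\mu_w<\infty .
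\]
The map $s\mapsto(-s_n,\dots,-s_1)$ sends $C_n^-$ into $C_n^+$, changes the sign of $S_n$, and carries $\mu_w$ to the measure of the reversed word. So $\sum_w\|\xi_w^-\|^2$ is finite as well. We obtain vectors $\xi^\pm=\bigoplus_w\xi_w^\pm\in\L\subset\H\otimes\H$ and a normal functional
\[
 \psi(X)=\big\<\xi^-,(\Phi\otimes\Phi')(X)\,\mathbf J\xi^+\big\>,\qquad X\in\N\botimes\M'.
\]

We claim that $\psi$ extends $\varphi$. By separate normality it suffices to compare them on $x\otimes y$ with $x=a_1\cdots a_n$ and $y=b_1\cdots b_m$ reduced. By Lemma \ref{cut},
\[
 \psi(x\otimes y)=\sum_{k,l}\big\<\xi^-,a_1\cdots a_k\Omega\otimes b_1\cdots b_l\Omega\big\>
 \big\<(a_{k+1}\cdots a_n)^*\Omega\otimes(b_{l+1}\cdots b_m)^*\Omega,\mathbf J\xi^+\big\>.
\]
Since $\xi^-$ and $\mathbf J\xi^+$ lie in $\L$, a term vanishes unless the two initial products have the same type and the two final products have the same type. If $x$ and $y$ have different types, we get $\psi(x\otimes y)=0$, and also $\varphi(x\otimes y)=\<x^*\Omega,y\Omega\>=0$. If both have type $w$, only the terms with $k=l$ remain. Put $z_j=a_j\otimes b_j$, $Z=z_1\cdots z_n$, $Z_k'=z_1\cdots z_k$ and $Z_k''=z_{k+1}\cdots z_n$. Then
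\begin{align*}
 \psi(Z)&=\sum_{k=0}^n\big\<\xi^-,\widehat{Z_k'}\big\>\big\<\xi^+,D^{1/2}\widehat{Z_k''}\big\>
 =\sum_{k=0}^n\big\<1_{C_k^-\times C_{n-k}^+}\Theta_w,D^{1/4}\widehat Z\big\>\\
 &=\<\Theta_w,D^{1/4}\widehat Z\>=\prod_{j=1}^n\varphi(z_j)=\varphi(Z),
\end{align*}
by \eqref{eq:partition}, \eqref{eq:beta} and \eqref{eq:product}. This proves the claim and the proposition.
\end{proof}

\subsection{The criterion}

The two propositions combine to give our main result.

\begin{theorem}\label{main}
Let $\N\subset\M$ be the free product of an arbitrary family $(\N_\k\subset\M_\k,\Omega_\k)_{\k\in K}$ in which at least two $\N_\k$ are different from $\CC\1$. Let $e$ be the unit of the diffuse summand of $\N$, let $\U$ be a free ultrafilter on $\mathbb N$, and put $\delta=\sum_\k(1-\|T_\k\|_2^{-2})$. The following are equivalent:
\begin{enumerate}[{\rm(a)}]
\item $\delta>1$;
\item $(\N e)'\cap e\M e=\CC e$;
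\item $(\N e)'\cap(e\M e)^\U=\CC e$.
\end{enumerate}
In particular, $\N'\cap\M=\CC\1$ if and only if $\N$ is a factor and $\delta>1$. Moreover, $\N\subset\M$ is quasi-split if and only if $\delta\le1$ and the family is not exceptional.
\end{theorem}
\begin{proof}
Proposition \ref{irreducible} is (a)$\Rightarrow$(c), and (c)$\Rightarrow$(b) is clear. Assume (b). Then $\N e$ is a factor, so the family is not exceptional by Theorem \ref{ueda}. If the inclusion were quasi-split, $\pi$ would give an irreducible normal representation of $\N e\botimes\M'$ on $e\H\ne0$. This is impossible, since that algebra is diffuse. So the inclusion is not quasi-split, and Proposition \ref{quasisplit} yields (a). The second assertion follows, because $\N'\cap\M=\CC\1$ forces $\N$ to be a factor, and then $e=\1$.

It remains to see that an exceptional family does not give a quasi-split inclusion. There the two nontrivial components have $t_\k=1$. For $a=a^*\in\N_\k^\circ$ this means $\|a\Omega\|^2=\|\Delta_{\M_\k}^{1/4}a\Omega\|^2=\<a\Omega,J_{\M_\k}a\Omega\>$, whence $\Delta_{\M_\k}^{1/2}a\Omega=J_{\M_\k}a\Omega=a\Omega$. So the modular group of $\M$ fixes $\N$ pointwise. Divide $e$ into projections $e_1,\dots,e_n\in\N$ with $\omega(e_i)=\omega(e)/n$. The projections $X_n=\sum_ie_i\otimes J_\M e_iJ_\M$ tend to $0$ $\sigma$-strongly, because $\|\widehat X_n\|^2=\omega(e)^2/n$. But $\varphi(X_n)=\omega(e)>0$, so $\varphi$ has no normal extension.
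\end{proof}

If $\N_\k$ is the range of a state-preserving conditional expectation, then $\Delta_{\N_\k}$ is the restriction of $\Delta_{\M_\k}$ and $p_\k=1-1/\dim\N_\k$. For two such components, the equivalence of (a) and (c) is the equivalence of (i) and (iii) in \cite[Theorem A]{GGKLN26}.

\section{Free products of half-sided modular inclusions}\label{hsmi}

We now compute $p_\k$ for inclusions generated by translations. The ingredients of the next lemma are well known (cf.\ \cite[Section 3.2]{BDL07}); we give the argument in a form that covers both one and two dimensions.

\begin{lemma}\label{translation}
Let $(\M_0,U,\Omega_0)$ come from a HSMI or a two-dimensional Borchers triple as in Section \ref{AQFT}, with $U$ not the trivial representation, and let $\N_0=\Ad U(a)(\M_0)\subset\M_0$. Then the $L^2$-embedding $T_0$ of this inclusion is not compact. If the only $U$-invariant vectors are the multiples of $\Omega_0$, then $\N_0$ is diffuse.
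\end{lemma}
\begin{proof}
Write $U(b)=e^{\mathrm{i}b\cdot P}$. By \eqref{eq:borchers}, $\Delta_{\M_0}^{it}\Delta_{\N_0}^{-it}=U(\Lambda_ta-a)$. The left-hand side has a bounded continuous extension to the strip $-\frac12\le\operatorname{Im}t\le0$, holomorphic inside, with value $T_0$ at $t=-\mathrm{i}/4$ \cite[Section 2]{BDL07}. On vectors with bounded spectral support for $P$, the right-hand side is entire in $t$. Therefore $T_0=\exp\big(\mathrm{i}(\Lambda_{-\mathrm{i}/4}a-a)\cdot P\big)$. This operator is normal and injective and commutes with $U$. If it were compact, its eigenspaces would be finite dimensional and total, and so the eigenvectors of $P$ would be total. However, an eigenvector $\xi$ with nonzero eigenvalue would by \eqref{eq:borchers} be orthogonal to $\Delta_{\M_0}^{it}\xi$ for all $t\ne0$, which contradicts continuity. Hence $P=0$, contrary to the assumption.

Suppose that $\xi$ is fixed by the modular group. Then $\<\xi,U(b)\xi\>=\<\xi,U(\Lambda_tb)\xi\>$, and for $b$ on a lightray $\Lambda_tb\to0$ as $t$ tends to $\infty$ or to $-\infty$. So $\xi$ is $U$-invariant. Under the uniqueness assumption the centralizer of the vacuum state on $\M_0$ is therefore trivial. Then $\M_0\ne\CC\1$ is a factor. It is not of type I, since otherwise the centralizer would contain all operators commuting with a density matrix. Thus $\N_0\cong\M_0$ is diffuse.
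\end{proof}

A free product of HSMIs is a HSMI, and its canonical endomorphism is ergodic if those of the components are \cite[Lemma 3.1, Proposition 3.3]{LTU19}. The next theorem removes from \cite[Theorem 3.5]{LTU19} the assumptions that the family is infinite and that its members are identical.

\begin{theorem}\label{th:hsmi}
Let $(\N\subset\M,\Omega)$ be the free product of any family of two or more nontrivial half-sided modular inclusions. If at least one of them has ergodic canonical endomorphism, then
\[
 \N'\cap\M=\N'\cap\M^\U=\CC\1 .
\]
Without ergodicity, if at least one of them is proper, the same conclusion holds if and only if $\N$ is a factor.
\end{theorem}
\begin{proof}
In both cases some component has nontrivial translations, so it has $p_\k=1$ by Lemma \ref{translation}. Any other component has $p_\iota>0$, and hence $\delta>1$. In the ergodic case $\N_\k$ is diffuse, so $\N$ is a factor. Theorem \ref{main} now applies.
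\end{proof}

\section{Free products of M\"obius covariant nets}\label{moebius}

Let $\A_\k$, $\k\in K$, be two or more nontrivial local M\"obius covariant nets with conformal Hamiltonians $L_{0,\k}$. Their free product $\A(I)=\bigvee_\k\lambda_\k(\A_\k(I))$ is a non-local M\"obius covariant net, whose conformal Hamiltonian $L_0$ acts on $\H_w$ as the sum of the $L_{0,\k_j}$ \cite[Proposition 4.1]{LTU19}. Its {\bf Hagedorn inverse temperature} is
\[
 \beta_{\mathrm H}=\inf\{s>0:\Tr e^{-sL_0}<\infty\},
\]
with $\inf\emptyset=\infty$. The proof of \cite[Theorem 4.4]{LTU19} gives the split property for inner distances $\ell>\beta_{\mathrm H}$. We can now describe all distances.

\begin{theorem}\label{th:nets}
We have $\beta_{\mathrm H}>0$. Let $\overline I\subset\tilde I$ and $\ell=\ell(\tilde I,I)$. Then $\ell\ge\beta_{\mathrm H}/2$ if and only if
\[
 \delta(\ell):=\sum_{\k\in K}\Big(1-\frac1{\Tr e^{-2\ell L_{0,\k}}}\Big)\le1 .
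\]
In this case $\A(I)\subset\A(\tilde I)$ is split and $\A(I)'\cap\A(\tilde I)$ is a type {\rm III} factor. If $\ell<\beta_{\mathrm H}/2$, then $\A(I)'\cap\A(\tilde I)=\CC\1$.
\end{theorem}
\begin{proof}
By \eqref{eq:character}, $\delta(\ell)$ is the number $\delta$ of this free product inclusion. The components are diffuse, so the family is not exceptional and $\A(I)$, $\A(\tilde I)$ are factors. They are of type III, having normal conditional expectations onto their type III components. By Theorem \ref{main} and Section \ref{split}, the inclusion is split with type III relative commutant if $\delta(\ell)\le1$, and irreducible otherwise.

With $t_\k=\Tr e^{-2\ell L_{0,\k}}-1$ we have $\Tr e^{-2\ell L_0}=\sum_wt_{\k_1}\cdots t_{\k_n}$. By Lemma \ref{words}, this is finite if and only if $\delta(\ell)<1$. The function $\delta(\cdot)$ is non-increasing, right-continuous by monotone convergence, and strictly decreasing where it is at most $1$. Hence $\delta(\ell)\le1$ if and only if $\delta(\ell')<1$ for all $\ell'>\ell$, which means $2\ell\ge\beta_{\mathrm H}$. Finally, each term of $\delta(\ell)$ tends to $1$ as $\ell\to0$, so $\beta_{\mathrm H}>0$.
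\end{proof}

For example, the $\mathrm U(1)$-current net has $\Tr e^{-sL_0}=\prod_{n\ge1}(1-e^{-ns})^{-1}$. In the free product of two copies of it, the inclusion is split if $\prod_{n\ge1}(1-e^{-2n\ell})\ge\frac12$ and irreducible otherwise. The threshold is $\ell\approx0.496$.

\section{Free products of Borchers triples}\label{borchers}

The free product $(\M,U,\Omega)$ of two-dimensional Borchers triples $(\M_\k,U_\k,\Omega_\k)$, in which $U$ acts on $\H_w$ as the tensor product of the $U_{\k_j}$, is again a Borchers triple \cite[Proposition 5.1]{LTU19}.

\begin{theorem}\label{th:borchers}
For the free product of any family of two or more nontrivial two-dimensional Borchers triples,
\[
 \Ad U(a)(\M)'\cap\M=\CC\1\qquad\text{for all }a\in W_{\mathrm R}.
\]
Thus all double cone algebras are trivial.
\end{theorem}
\begin{proof}
The inclusion $\Ad U(a)(\M)\subset\M$ is the free product of the inclusions $\Ad U_\k(a)(\M_\k)\subset\M_\k$. By Lemma \ref{translation}, all $p_\k=1$ and all the smaller algebras are diffuse. So $\delta\ge2$ and $\Ad U(a)(\M)$ is a factor, and Theorem \ref{main} applies.
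\end{proof}

In particular, the free product of two massive free fields, whose two-particle S-matrix is computed in \cite[Section 5]{LTU19}, does not define a Haag--Kastler net, even if a minimal size of localization regions is allowed.

\appendix
\section{Sums over words and a random walk estimate}\label{walk}

Let $t_\k\in[0,\infty]$, $\k\in K$, with at least two $t_\k>0$. Define $p_\k$ and $\delta$ as in Section \ref{inclusions}, and put $t_w=t_{\k_1}\cdots t_{\k_n}$. We discard the indices with $t_\k=0$. If $\delta\le1$, then $C=\sup_\k(1-p_\k)^{-1}$ is finite, and
\begin{equation}\label{eq:markov}
 t_w=\frac{P(w)}{1-p_{\k_n}},\qquad\text{where}\quad
 P(w)=p_{\k_1}\prod_{j=2}^n\frac{p_{\k_j}}{1-p_{\k_{j-1}}} .
\end{equation}
If $\delta=1$, then $P$ is the law of the Markov chain with initial distribution $(p_\k)$ and transition probabilities $p_\k/(1-p_\iota)$ from $\iota$ to $\k\ne\iota$.

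\begin{lemma}\label{words}
$\sum_wt_w<\infty$ if and only if $\delta<1$.
\end{lemma}
\begin{proof}
For $\delta<1$ we have $\sum_{\k\ne\iota}p_\k/(1-p_\iota)\le\delta$, so $\sum_{|w|=n}t_w\le C\delta^n$. For $\delta=1$, \eqref{eq:markov} gives $\sum_{|w|=n}t_w\ge1$ for all $n$. The case $\delta>1$ reduces to $\delta=1$ by decreasing the $t_\k$.
\end{proof}

\begin{lemma}\label{green}
Let $\mu_\k$ be symmetric measures on $\RR$ of mass $t_\k$. Assume that $\delta<1$, or that $\delta=1$ and some $\mu_\k$ is not concentrated at $0$. Then, in the notation of the proof of Proposition \ref{quasisplit},
\[
 \sum_{n\ge1}\sum_{|w|=n}\int_{C_n^+}e^{-S_n}\,d\mu_w<\infty .
\]
\end{lemma}
\begin{proof}
Each integral is at most $t_w$, so Lemma \ref{words} settles the case $\delta<1$. Let $\delta=1$. Run the Markov chain $(\k_j)$ and, given the chain, choose independent steps $s_j$ with laws $\mu_{\k_j}/t_{\k_j}$. Let $\tau$ be the first $n$ with $S_n<0$, and let $N_r$ be the number of $n<\tau$ with $S_n\le r$. By \eqref{eq:markov}, the sum in question is at most
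\[
 C\,\mathbb E\sum_{n<\tau}e^{-S_n}\le C\sum_{r=1}^\infty e^{1-r}\,\mathbb EN_r .
\]
It suffices to prove that $\mathbb EN_r=O(r^2)$.

Choose $\iota$ and $c>0$ with $\mu_\iota(\{|s|\ge c\})>0$. From any state other than $\iota$, the chain moves to $\iota$ with probability at least $p_\iota$, and from $\iota$ it moves to another state. So there is $\theta>0$ such that, whatever the past, one of the next two steps has $|s_j|\ge c$ with probability at least $\theta$. Let $m=\lceil8(1+r^2/c^2)/\theta\rceil$, and condition on the past up to a time $n$.

Among the next $m$ pairs of steps, the number of pairs containing such a step stochastically dominates a binomial variable with parameters $m$ and $\theta$. By Chebyshev's inequality it is at least $m\theta/2$ with probability at least $1-4/(m\theta)\ge1/2$. On this event
\[
 Q:=\sum_{j=n+1}^{n+2m}s_j^2\ge c^2m\theta/2>4r^2 .
\]
Given the $\k_j$ and the $|s_j|$, the increment $Y=S_{n+2m}-S_n$ is a sum with independent symmetric signs. Its conditional second moment is $Q$ and its conditional fourth moment is at most $3Q^2$. By the Paley--Zygmund inequality and symmetry, $Y\le-\sqrt Q/2$ with conditional probability at least $\frac12\cdot\frac9{16}\cdot\frac13=\frac3{32}$. Altogether, $Y<-r$ with probability at least $3/64$.

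Thus, whenever $S_n\le r$, we have $\tau\le n+2m$ with conditional probability at least $3/64$. Cover the times counted by $N_r$ successively by intervals of $2m$ integers, each starting at the first such time not yet covered. By the strong Markov property the expected number of intervals is at most $64/3$. Hence $\mathbb EN_r\le128m/3=O(r^2)$.
\end{proof}

\end{document}
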